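# Pseudolocality and Global Existence Theorems of the Network Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The network flow moves a system of curves with triple junctions by curvature. Its short time existence is classical, but edges and faces may collapse in finite time. It has been unknown whether the flow can always be restarted, and whether the restarting times can accumulate. We settle both questions for networks in a flat torus, and hence for compact planar networks without end points. Every regular network has an evolution for all time which is a smooth flow of regular networks except at finitely many times. The main tool is a pseudolocality theorem which holds across topological changes and assumes nothing about multiplicities or the lengths of edges.

## 1. Introduction

Let $\mathbb T$ be a flat two-dimensional torus. A *regular network* $N\subset\mathbb T$ is a finite union of smooth embedded arcs and closed curves, called *edges*. The edges meet only at the ends of the arcs, and these ends come together in threes, at angles $2\pi/3$, in points called *junctions*. We allow $N$ to be disconnected or empty. The components of $\mathbb T\setminus N$ are the *faces*. The *network flow* moves each edge $\gamma$ by
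$$\langle\partial_t\gamma,\nu\rangle=k \tag{1.1}$$
and preserves the angle condition. Here $\nu$ is the unit normal and $k$ is the curvature. This is Mullins' model of grain growth.

Short time existence was proved in [BR], [MNT], [GMP], and global weak solutions were constructed in [B], [KT]. A program to obtain a global classical solution, by restarting at each singular time, is described by Mantegazza, Novaga, Pluda and Schulze [MNPS]. It meets three difficulties.

- The description of the limit network depends on the multiplicity one conjecture and on the uniqueness of blow-ups; see also [MNP2].
- The restarting theorems [INS], [LMPS] need bounded curvature and distinct tangents, which are not known when a face vanishes.
- The singular times might accumulate. This is singled out in [MNPS] as the main problem for long time existence.

The first singularity is understood for networks with at most two junctions [MNP1]. Finiteness of the number of singular times was proved for symmetric networks with two junctions [NS].

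Our main result carries out the program for all networks without end points.

**Theorem 1.1.** *Let $N_0\subset\mathbb T$ be a regular network. There are finitely many times $0=T_0<T_1<\dots<T_l<T_{l+1}=\infty$ and a smooth flow of regular networks $N_t$ on each $(T_i,T_{i+1})$, starting from $N_0$, such that the following hold for $1\le i\le l$.*

*(i) As $t\uparrow T_i$, $N_t$ converges to a finite embedded graph $\Gamma_i$. As $t\downarrow T_i$, it converges to the graph $\Gamma_i'$ obtained from $\Gamma_i$ by repeatedly deleting isolated points and edges with a free end. Both limits hold as measures, and smoothly outside a finite set. We have $\Gamma_i'=\Gamma_i$ unless a face vanishes at $T_i$.*

*(ii) Just after $T_i$, the network is obtained topologically from $\Gamma_i'$ by replacing vertices with trees. Thus faces are never created, split or merged.*

*Moreover $\sup_{N_t}|k|\to0$ as $t\to\infty$.*

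The deletion in (i) cannot be avoided, because a loop attached to a single edge may shrink to a point. We do not claim that the continuation is unique. We also do not treat fixed end points, where an additional restarting rule is needed.

**Corollary 1.2.** *Every compact regular network in $\mathbb R^2$ has such an evolution, which becomes empty in finite time after finitely many singular times.*

When no face vanishes, the only singularity is a *flip*: an edge shrinks to a point and a new edge opens across it (Definition 2.2). The next theorem does not depend on how the flips are constructed.

**Theorem 1.3.** *A flow with flips in $\mathbb T\times[0,T)$, $T\le\infty$, has only finitely many flips.*

Faces are allowed to vanish at the time $T$. Both theorems rest on the following pseudolocality theorem. We say that $N$ has *length ratios at most $D$* if $\mathcal H^1(N\cap B_r(x))\le Dr$ for all the balls in the region considered.

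**Theorem 1.4.** *For all $n,D,\alpha>0$ there is $\varepsilon>0$ with the following property. Let $N_t$ be a flow with flips in $B_8\times[-4,4]$, with at most $n$ junctions and length ratios at most $D$. If*
$$\int_{-4}^4\int_{N_t\cap B_8}k^2\,ds\,dt\le\varepsilon,$$
*then $B_1\times[-1,1]$ contains no flip, and $|k|\le\alpha$ there.*

The model is the pseudolocality theorem of Chen and Yin [CY] for the mean curvature flow. They combine a localized form of Huisken's monotonicity formula [H] with Perelman's point-picking [P], and we follow this scheme. Their hypothesis that the initial data be a single graph is not available, since blow-ups of networks may have several sheets. A hypothesis at the initial time alone would not suffice either, since two close sheets can be swept away at once by a tip arriving from far away.

We add two ingredients. An exact identity shows that tangent directions created in a bounded region cannot disappear there. A capacity estimate shows that they cannot leave the region without a definite loss of length.

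Other ideas are borrowed as follows. The integral estimates of Section 3 adapt [MNT] and [MMN]. The use of the angle function and the gluing of expanders come from Neves [N] and Ilmanen, Neves and Schulze [INS]. Section 5 uses the Łojasiewicz method of Simon [S]; compare [CS] and [PP]. The growth of the distance between close sheets is also central in the work of Bamler and Kleiner [BK]. We neither assume nor prove the multiplicity one conjecture. Degenerate shrinkers with multiple curves appear in [CL], and our proof allows double rays throughout.

Section 2 collects formulas and known results, and Section 3 gives a derivative estimate. Theorem 1.4 is proved in Section 4. Section 5 studies blow-up limits. In Section 6 we prove Theorem 1.3 and describe the limit network. Section 7 restarts the flow, and Section 8 completes the proof.

## 2. Preliminary estimates

We lift to $\mathbb R^2$ whenever convenient. On an oriented edge, $s$ is the arclength, $\tau$ is the tangent, and $\nu=J\tau$, where $J$ is the rotation by $\pi/2$. The direction of $\tau$ modulo $\pi/3$ is independent of the orientation and continuous across junctions. We call it the *phase* $\theta$. With $\partial_t$ taken in the normal direction,
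$$\theta_s=k,\qquad\theta_t=k_s,\qquad k_t=k_{ss}+k^3,\qquad\partial_t\,ds=-k^2ds.$$
At a junction, orient the three edges outward and write its velocity as $a_i\tau_i+k_i\nu_i$. Since $\sum\tau_i=0$ and the phase is continuous,
$$\sum a_i=\sum k_i=0,\qquad k_{i,s}+a_ik_i\ \text{ is independent of } i. \tag{2.1}$$
Let $f$ be a function of the phase and $\chi(x,t)$ a test function. By (2.1) all junction terms cancel, and
$$\frac d{dt}\int f\chi=-\int f''k^2\chi+\int f\,(\chi_t+\chi_{ss}+k\,\partial_\nu\chi-k^2\chi). \tag{2.2}$$
For $\chi=\rho_{p,T}=(4\pi(T-t))^{-1/2}e^{-|x-p|^2/4(T-t)}$, the last bracket equals
$$-\rho_{p,T}\Big(k+\frac{\langle x-p,\nu\rangle}{2(T-t)}\Big)^2 .$$
Taking $f=1$ gives Huisken's formula. It bounds the length ratios, on balls of bounded radius, uniformly for $t\ge t_0>0$. The limit of $\int\rho_{p,T}$ as $t\uparrow T$ is the *density* at $(p,T)$. Weak limits of flows with bounded length ratios are integral Brakke flows [I].

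A junction is never the nearest point of a network to an outside point. Hence the usual avoidance principle holds for disjoint flows. Comparison with circles gives
$$\operatorname{dist}(x,N_{t'})\le\sqrt{2(t-t')}\qquad\text{for }x\in N_t,\ t'<t. \tag{2.3}$$

By the Gauss–Bonnet formula, the area of a face with $m$ corners and Euler characteristic $e$ satisfies
$$A'=m\pi/3-2\pi e. \tag{2.4}$$
Summing over the faces shows that there are at most twice as many junctions as faces. Suppose next that a fixed vertical segment between two graphical edges $u_1<u_2$ cuts off, on its left, a disc with $m$ corners at junctions. The area of this disc satisfies
$$A'=\arctan u_2'-\arctan u_1'+(m-3)\pi/3. \tag{2.5}$$

**Lemma 2.1.** *Let $v$ be a unit vector. Let $p\in N$ be a junction, or a point where a unit tangent makes an angle at most $\pi/3$ with $v$. Then $N$ contains arbitrarily long paths from $p$ whose tangent makes an angle at most $\pi/3+\int|k|$ with $v$, the integral being taken along the path.*

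*Proof.* One of the three tangents at a junction is within $\pi/3$ of $v$. At each later junction the path can turn by $\pm\pi/3$, and we turn towards $v$. ∎

We use three known results.

**(E)** [BR], [MNT], [GMP], [MNPS]. A regular network has a flow of regular networks on a maximal time interval, smooth for $t>0$. The flow is smooth up to $t=0$ if the compatibility conditions of all orders hold. This is the case when, near each junction, the network is a time slice of a smooth flow.

**(R)** [INS], [MNPS, §9]. Suppose smooth network flows with bounded length ratios converge weakly to a flow of density at most $3/2$ at $(p,t)$. Then near $(p,t)$, and up to their final time, they converge smoothly and with multiplicity one to a flow of regular networks. In particular, a smooth flow on $[0,T)$ extends smoothly up to $T$ near every point of density at most $3/2$.

**(X)** [MS], [INS, §4]. For any $m\ge2$ distinct rays from the origin there is a *tree expander* asymptotic to them. This is a connected regular network without cycles, with $m$ ends, which satisfies $k=\langle x,\nu\rangle/2$. Two tree expanders with the same rays and in the same topological class coincide.

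A *cross* is the union of two lines through the origin at an angle $\pi/3$, each of multiplicity one.

**Definition 2.2.** A point $(p,t_0)$ is a *flip* if the following hold.

- In a small disc about $p$, the network is a tree with four ends shortly before and after $t_0$.
- As $t\uparrow t_0$, $|t-t_0|^{-1/2}(N_t-p)$ converges as a measure to a cross.
- As $t\downarrow t_0$, it converges locally smoothly to a tree expander asymptotic to this cross.

A *flow with flips* is a family $N_t$ whose length measure is continuous in $t$, and which is a smooth flow of regular networks outside a locally finite set of flips.

For such a flow, integrals of continuous functions of the position and the tangent line are continuous in time. So (2.2)–(2.4) remain valid in integrated form. The faces persist and their areas are Lipschitz in time.

A straight edge of an expander is radial, so an expander with two junctions has a curved edge. By (X), a cross has finitely many tree expanders. Hence there is a universal $\alpha_0>0$ such that
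$$\text{just after a flip, the phase changes by more than }\alpha_0\text{ along paths arbitrarily near it.} \tag{2.6}$$

## 3. Higher derivative estimates for the network flow

The constants in this section do not depend on the lengths of the edges.

**Lemma 3.1.** *Suppose $N_t$ is smooth in $B_1\times[-1,0]$, has at most $n$ junctions and length ratios at most $D$, and satisfies $|k|\le1$. Then $\int_{N_0\cap B_{1/2}}k_s^2\le C(n,D)$.*

*Proof.* Let $\zeta$ be a cut-off function supported in $B_{3/4}\times(-1,0]$ and equal to $1$ on $B_{1/2}\times\{0\}$. The $a_i$ are bounded, and (2.1) gives $\sum k_ik_{i,s}=-\sum a_ik_i^2$. Hence $\frac d{dt}\int\zeta^2k^2\le-\int\zeta^2k_s^2+C$, and
$$\iint\zeta^2k_s^2\le C. \tag{3.1}$$
From $\partial_tk_s=k_{sss}+4k^2k_s$ we obtain
$$\frac d{dt}\int\zeta^4k_s^2\le-\int\zeta^4k_{ss}^2+C\int\zeta^2k_s^2-\sum_{\rm junctions}\zeta^4\sum_i\big(2k_{i,s}k_{i,ss}+a_ik_{i,s}^2\big).$$

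The derivative of $k_i$ along a junction is $\dot k_i=k_{i,ss}+k_i^3+a_ik_{i,s}$, and $\sum\dot k_i=0$. The numbers $a_i+\sqrt{-1}\,k_i$ are the products of one complex number $z$ with the cube roots of unity. Therefore
$$\sum k_{i,s}\dot k_i=-\sum a_ik_i\dot k_i=\frac14\frac d{dt}\operatorname{Re}z^3.$$
So $H=\int\zeta^4k_s^2+\frac12\sum_{\rm junctions}\zeta^4\operatorname{Re}z^3$ satisfies
$$H'\le-\int\zeta^4k_{ss}^2+C\int\zeta^2k_s^2+C+C\sup(\zeta^2k_s)^2.$$

The function $k_s$ is independent of the orientation, and by (2.1) its jumps at junctions are bounded. Integrate it along an embedded path of small length $\ell$ given by Lemma 2.1. This yields
$$\sup(\zeta^2k_s)^2\le C\ell\int\zeta^4k_{ss}^2+\frac C\ell\int\zeta^2k_s^2+C.$$
Fix $\ell$ small, integrate in time, and use (3.1). ∎

**Corollary 3.2.** *If in addition $|k|\ge\kappa>0$ at $(0,0)$, then the phase changes by at least $c(n,D,\kappa)>0$ along some path in $N_0\cap B_{1/2}$.*

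*Proof.* Leave the origin in the direction in which $\theta$ increases. If we reach a junction with $\theta_s=k>0$, then (2.1) gives an outgoing edge with $\theta_s\ge k/2$, and we follow it. Along edges of total length $\ell$, the curvature changes by at most $C\sqrt\ell$. Choose $\ell<1/2$ with $C\sqrt\ell\le2^{-n-1}\kappa$.

Until the path has length $\ell$ or meets itself, we have $\theta_s\ge2^{-n-1}\kappa$. So the phase increases by at least $2^{-n-1}\kappa\ell$, or by at least $\pi/3$ around a loop. ∎

## 4. Pseudolocality theorem

For a closed arc $\mathcal J$ of phases, let $S_{\mathcal J}$ be the closed set consisting of the flips and of the points $(x,t)$ of the flow with $\theta\in\mathcal J$. We begin with the identity mentioned in the introduction.

**Lemma 4.1.** *Let $N_t$ be a flow with flips in an open subset of $\mathbb R^2\times\mathbb R$, and let $K$ be a compact, relatively open subset of $S_{\mathcal J}$. Then $k=0$ at every smooth point of $K$ whose phase is interior to $\mathcal J$.*

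*Proof.* Choose a smooth $\pi/3$-periodic function $g\ge0$ which is positive exactly in the interior of $\mathcal J$. By Fourier series, $f''+f=g$ has a $\pi/3$-periodic solution. Consider the Cahn–Hoffman vector $W=f(\theta)\tau+f'(\theta)\nu$. In space-time it satisfies $dW=g\,\nu\,d\theta$, and $\sum W_i=0$ at each junction.

Choose a compactly supported $\chi(x,t)\ge0$ which equals $1$ near $K$ and $0$ near $S_{\mathcal J}\setminus K$. Put
$$Z(t)=-\int\chi\langle x,W_s\rangle=\int\chi f+\int\chi_s\langle x,W\rangle.$$
The second expression shows that $Z$ is continuous across flips.

Between flips, parametrize the edges by $\gamma(u,t)$ on fixed intervals. The derivatives of $\chi$ vanish wherever $dW\ne0$. Integrating by parts, we get
$$Z'=-\int\chi\langle\gamma_t,W_u\rangle\,du+\int\chi\langle\gamma_u,W_t\rangle\,du=-\int\chi\,g(\theta)k^2\,ds.$$
Since $Z=0$ before and after the support of $\chi$, we have $\iint\chi gk^2=0$. ∎

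**Lemma 4.2.** *Let $\beta>0$. If $\varepsilon$ in Theorem 1.4 is small, depending on $D$ and $\beta$, then the phase changes by at most $\beta$ along every path in $N_t\cap B_2$, at every time $|t|\le2$ without flips.*

*Proof.* Choose times $t_1\in(-4,-3)$ and $t_2\in(3,4)$ without flips such that $\int_{B_8}k^2\le2\varepsilon$. At these times $\int_{B_8}|k|\le C\sqrt\varepsilon$.

A compact connected network has $\int|k|\ge1$, because its length is $-\int k\langle x-p,\nu\rangle$ for any of its points $p$. So at these times every component which meets $B_7$ reaches $\partial B_8$, and there are at most $8D$ such components. The phases taken in $B_7$ at $t_1$ and $t_2$ therefore lie in at most $16D$ arcs of total length $C\sqrt\varepsilon$.

Given any arc of length $\beta$, we can thus choose a subarc of length $c(D)\beta$ which contains none of these phases. Let $\mathcal J$ be its middle third. Let $0\le f\le1$ be supported in the subarc and equal to $1$ on $\mathcal J$.

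Apply (2.2) from the time $t_1$, with a fixed cut-off function in $B_7$, and use $\int f\chi_{ss}=-\int f'k\chi_s$. We get $\int_{N_t\cap B_6}f\le C\sqrt\varepsilon$ on $[t_1,t_2]$.

Next apply (2.2) with $\chi=\psi\rho_{p,t}$, where $|p|\le3$ and $\psi$ is supported in $B_6$ and equals $1$ on $B_4$. If $(p,t)$ is a smooth point with phase in $\mathcal J$, then
$$1\le C\sqrt\varepsilon+C\int_{t_1}^t\int_{B_8}\rho_{p,t}\,k^2. \tag{4.1}$$

Let $\mathfrak m$ be the image of $k^2\,ds\,dt$ under $(x,t)\mapsto(|x|,t)$. Let $U(r,t)$ be the convolution of $\mathfrak m$ with the one-dimensional heat kernel. Since $|x-p|\ge\big||x|-|p|\big|$, (4.1) gives $U(|p|,t)>c_0$, with $c_0>0$ independent of $\varepsilon$.

Add to $\mathfrak m$ point masses of total mass $\varepsilon$ just before the finitely many flips, so that this inequality holds on all of
$$S=S_{\mathcal J}\cap(\overline B_3\times[t_1,t_2]).$$
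The function $U$ is a nonnegative, lower semicontinuous supersolution of the heat equation, and $\int U\,dr\le2\varepsilon$ at every time.

We claim that no connected subset of $S$ meets both $\{|x|\le2\}$ and $\{|x|=3\}$. Otherwise the open set $\{U>c_0,\ |t|<5\}$ contains a path from $r=2$ to $r=3$. The minimum principle in the region above this path gives
$$U(r,6)\ge c_0e^{-11\pi^2}\sin\pi(r-2),\qquad 2\le r\le3.$$
For small $\varepsilon$ this contradicts $\int U\,dr\le2\varepsilon$.

Since $S$ is compact, it now splits into two disjoint compact sets, one containing $S\cap\{|x|\le2\}$ and the other containing $S\cap\{|x|=3\}$. The first set meets neither $t=t_1$ nor $t=t_2$, so Lemma 4.1 applies to it. Hence the phase cannot cross $\mathcal J$ along a path in $N_t\cap B_2$. The arc of length $\beta$ was arbitrary. ∎

**Proof of Theorem 1.4.** We may assume $\alpha\le1$. Take $\beta<\alpha_0$. By (2.6) and Lemma 4.2, there is no flip in $B_2\times(-2,2)$.

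Suppose $|k|>\alpha$ at a point of $B_1\times[-1,1]$. We use point-picking as in [CY]. At a point with $|k|=Q$, consider the backward parabolic cylinder of radius $\alpha/4Q$. If it contains a point with $|k|>2Q$, move to that point and repeat. All these cylinders lie in $B_{3/2}\times[-3/2,1]$, where the flow is smooth, so the process stops.

Rescale the last cylinder to unit size. Then $|k|\le1$ on it and $|k|=\alpha/4$ at its center. If $\beta<c(n,D,\alpha/4)$, Corollary 3.2 contradicts Lemma 4.2. ∎

## 5. Blow-up limits

For a flow with flips and a center $(p,T)$, put
$$M_\sigma=\frac{N_t-p}{\sqrt{T-t}},\qquad\sigma=-\log(T-t),\qquad\rho=\frac{e^{-|x|^2/4}}{\sqrt{4\pi}},\qquad\varphi=k+\tfrac12\langle x,\nu\rangle.$$
Then $M_\sigma$ has normal velocity $\varphi$. The function $F(\sigma)=\int_{M_\sigma}\rho$ satisfies $F'=-\|\varphi\|^2$, where $\|\cdot\|$ is the norm of $L^2(\rho\,ds)$. Using countably many $C^1$ test functions, we choose a distance $d$ for weak convergence such that
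$$d(M_\sigma,M_{\sigma'})\le\int_\sigma^{\sigma'}\big(\|\varphi\|+\|\varphi\|^2\big). \tag{5.1}$$

Let $(r,\vartheta)$ be polar coordinates, and let $\omega$ be the angle from $x$ to $\tau$. The *torque* $\lambda=\rho\langle Jx,\tau\rangle=\rho r\sin\omega$ satisfies
$$\lambda_s=\rho\langle x,\tau\rangle\varphi,\qquad\sum\lambda_i=0\ \text{ at junctions}. \tag{5.2}$$

Let $M'$ be a union of components of $M_\sigma\setminus B_{R_0}$, with outward tangents $\tau_i$ on $\partial B_{R_0}$. For a vector field $Y$, integration of $(\rho\langle Y,\tau\rangle)_s$ gives
$$\int_{M'}\rho\Big(\langle D_\tau Y,\tau\rangle-\tfrac12\langle x,Y\rangle+\varphi\langle Y,\nu\rangle\Big)=-\sum_i\rho\langle Y,\tau_i\rangle. \tag{5.3}$$
We shall use the three fields
$$Jx,\qquad(\vartheta-\vartheta_0)Jx,\qquad y(r)\partial_r\quad\text{with }y=\rho^{-1}\int_r^\infty\rho.$$
For them, the sum of the first two terms in the bracket equals $0$, $\sin^2\omega$ and $-1+O(r^{-2})\sin^2\omega$, respectively.

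Call a sequence $M^j=M^j_{\sigma_j}$ *almost shrinking* if the decrease of $F$ over $[\sigma_j-1,\sigma_j+1]$ tends to zero. The flows and the centers may vary, but $n$ and $D$ are fixed.

**Lemma 5.1.** *Let $M^j$ be almost shrinking.*

*(a) For every $R$ and all large $j$, there is no flip and $|k|\le C(R)$ in $B_R$ for $|\sigma-\sigma_j|\le1/2$.*

*(b) Along a subsequence, each junction converges or goes to infinity, and the edges converge locally in $C^1$ to points or to solutions of $\varphi=0$. Outside a ball, the limit measure $\Sigma$ is a finite union of radial rays with integer multiplicities.*

*(c) Suppose that in each ball $M^j$ has no cycle for large $j$. Then $\Sigma$ is empty, or a line through $0$ with multiplicity, or a union of rays from $0$ which is the limit of one tree whose junctions tend to $0$.*

We call such a limit $\Sigma$ a *shrinker*.

*Proof.* On a parabolic cylinder of radius $\ell$ centered in $B_R$, we have $\ell^{-1}\iint k^2\le CR^2\ell^2+o(1)/\ell$. So (a) follows from Theorem 1.4 with $\ell$ small and fixed.

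The speeds of the edges and of the junctions are then locally bounded. Also $\|\varphi\|\to0$ at suitable times $\sigma_j+o(1)$. This gives the convergence in (b).

On each limit edge $\lambda$ is constant, and $|\lambda|\le r\rho$. An edge of infinite length is unbounded, by the length bound, so it has $\lambda=0$ and is radial. A limit edge which does not end at a junction is therefore a line through $0$ or a closed curve. A closed curve meets $B_2$, since $(r^2)_{ss}=2-r^2$ at its point nearest to $0$. So there are finitely many limit edges, and (b) follows.

In (c), $\lambda$ is a conserved flux on a finite forest which vanishes on all ends. So $\lambda\equiv0$, all edges are radial, and all junctions lie at $0$. By Lemma 2.1, the complementary sectors of a component with a junction have angles at most $2\pi/3$. They leave no room for another component. Lines which do not cross coincide. ∎

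**Lemma 5.2.** *Suppose two adjacent sheets of $M^j$ converge to the same arc. Follow the thin region between them, which we call a strip, in one direction. Either both edges continue without junctions along the whole limit solution in that direction, or the strip ends. In the second case the sheets are joined by two edges of length $o(1)$, and the face has exactly three corners there.*

*Proof.* By uniqueness for the equation $\varphi=0$, both edges converge to the same solution until one of them reaches a junction. No other part of $M^j$ lies between them. Indeed, apply Lemma 2.1 with $v$ transversal to the sheets. Such a part would have to be a curve without junctions running along the sheets, and it would continue back to where they were adjacent.

At the junction, the boundary of the face turns by $\pi/3$ towards the other sheet. On the scale of the width the edges are almost straight, and every further corner turns in the same sense. The boundary has a bounded number of corners, cannot cross itself, and cannot run back between the sheets. So it joins the other sheet after a total turn of $\pi$. ∎

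**Lemma 5.3.** *A shrinker sufficiently close to a double line through $0$ is a double line.*

*Proof.* In a large ball $B_{2R_0}$, the shrinker $\Sigma$ consists of two ordered graphs without junctions, by Lemmas 5.1(a) and 2.1. Their difference is a nonnegative solution of a linear equation close to $u''-xu'/2+u/2=0$. The even solution of the latter has two zeros in $(-2,2)$. By Sturm's separation theorem the graphs coincide.

By (2.3) for the flow $\sqrt{-t}\,\Sigma$, the set $\Sigma\setminus B_{R_0}$ lies in two disjoint wedges. In each wedge, (5.3) with $Y=Jx$ shows that the common torque of the two sheets vanishes. Then $Y=\vartheta Jx$ gives $\sin\omega\equiv0$. So $\Sigma$ is radial and has no junctions. ∎

To restart the flow we need the directions of the rays to be unique. The difficulty is that two sheets over a multiple ray may be joined far from the origin. Their interaction is exponentially small in the reciprocal of the angle between them, so an analytic gradient inequality is not enough.

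We use Kurdyka's theorem [K] in the o-minimal structure $\mathbb R_{\rm an,exp}$ [DM]. Let $G>0$ be differentiable and definable on a bounded open set. The theorem gives a positive increasing definable $C^1$ function $\Psi$ such that
$$\Psi'(G)\,|\nabla G|\ge1\quad\text{wherever }G\text{ is small}. \tag{5.4}$$
Definable functions of one variable are monotone near $0$, and $\Psi'$ is integrable. Hence
$$g\log(1/g)\,\Psi'(g)\to0\quad\text{as }g\to0. \tag{5.5}$$

**Theorem 5.4.** *Let $N_t$ be a flow with flips in $\mathbb T\times[0,T)$, $T<\infty$. For every $p$, $M_\sigma$ converges to a shrinker as $\sigma\to\infty$.*

*Proof.* Let $\Theta=\lim F$, and let $\Sigma$ be the limit along a sequence $\sigma_j\to\infty$. Choose disjoint narrow wedges about its distinct rays. Choose $R_0$ so large that $\Sigma\setminus B_{R_0/2}$ consists of these rays, and that the points of $\partial B_{R_0}$ outside the wedges have distance more than $3$ from $\Sigma$.

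Suppose $d(M_\sigma,\Sigma)\le\varepsilon_1$ on $[\sigma_0,\sigma_1]$, with $\varepsilon_1$ small and $\sigma_0$ large. Put
$$\delta=\|\varphi\|+e^{\sigma_0-\sigma},\qquad E=F-\Theta+e^{2(\sigma_0-\sigma)}.$$
We shall find a nonincreasing function $h$, integrable near $0$ and independent of $\sigma_0,\sigma_1$, such that
$$\delta\,h(E)\ge1. \tag{5.6}$$

This suffices. Indeed $E'\le-\delta^2/2$, so $\delta\le-2h(E)E'$. We may take $\sigma_0=\sigma_j-b_j$, where $b_j\to\infty$ slowly. Then $\int_{\sigma_j}^{\sigma_1}\delta\le2\int_0^{E(\sigma_j)}h\to0$. By (5.1), the flow never leaves the neighborhood, and it converges to $\Sigma$.

In proving (5.6) we may assume that $\delta$ is small. Write $M=M_\sigma$.

*Step 1: the ends.* By Lemmas 5.1 and 2.1, $M\cap\{R_0\le r\le2R_0\}$ consists of $m$ almost radial arcs. Let $\vartheta_i$ and $\lambda_i$ be their polar angles and outward torques at $r=R_0$. Put
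$$\mu=\delta+\max|\lambda_i|,\qquad L=\log(1/\mu),\qquad R=R_0e^{(\sigma-\sigma_0)/2}.$$
Then $\mu$ is small and $R\ge R_0e^{L/2}$.

Apply (2.3) from each time in $[\sigma_0,\sigma]$. It shows that $M^{\rm out}=M\cap\{R_0\le r<R\}$ lies in the wedges. We use (5.3) on the components of $M^{\rm out}$, cutting off near $r=R$. The resulting errors, and the Gaussian length of $M\setminus B_{R-1}$, are $O(e^{-R^2/5})=O(\delta^2)$.

For each component $K$, let $\vartheta_K$ be one of its angles $\vartheta_i$, or the direction of its wedge if it has none. Let $K(i)$ be the component containing the $i$th arc. The first two fields give
$$\sum_{i\in K}\lambda_i=O(\delta), \tag{5.7}$$
$$I:=\int_{M^{\rm out}}\rho\sin^2\omega=-\sum_i\lambda_i(\vartheta_i-\vartheta_{K(i)})+O\big(\delta\|r(\vartheta-\vartheta_K)\|+\delta^2\big). \tag{5.8}$$
In particular $I\le C\mu$.

Call a point *bad* if it is a junction or has $|\sin\omega|\ge1/2$. Suppose a bad point has radius $r\in[2R_0,R/2]$ with $\rho(r)\ge\delta^2$. On the ball of radius $c/r$ about it, $\rho$ is comparable to $\rho(r)$, and $\int|k|$ is small if $c$ is small. Lemma 2.1, with $v$ in the angular direction, then gives
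$$I\ge c\rho(r)/r. \tag{5.9}$$
So there is no bad point with $R_0\le r\le\sqrt L$, and in this annulus $M$ consists of the $m$ arcs. By (5.2), $|\sin\omega|\le C\mu^{3/4}$ on them, so $\vartheta$ changes by $O(\mu^{1/2})$ on each.

*Step 2: the angles.* We claim that
$$|\vartheta_i-\vartheta_{K(i)}|\le C/L. \tag{5.10}$$
The end of a strip puts a junction on both of its sheets. So, by Lemma 5.2, there are two cases for a multiple ray.

In the first case, all its sheets cross $B_{R_0}$ without junctions. By (5.2), each is within $C\mu$ of a diameter. The sheets are disjoint, so their angles differ by $O(\mu)$.

In the second case, all its strips end inside $B_{R_0}$. Consider a strip lying between two arcs which are connected in $M^{\rm out}$. It belongs to a face contained in $B_R$. Before rescaling, this face lies in a ball of radius $R_0e^{-\sigma_0/2}$. Since $\sigma_0$ is large, it is one of the faces whose area tends to zero at $T$. By (2.4), its rescaled area is at most $C$.

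If the strip has angle $b$ at $r=R_0$, Step 1 shows that this area is at least $(b-C\mu^{1/2})(L-R_0^2)/2$. This proves (5.10).

It follows that $\|r(\vartheta-\vartheta_K)\|\le C/L$. Thus (5.8) becomes
$$I=-\sum\lambda_i(\vartheta_i-\vartheta_{K(i)})+O(\delta/L)\le C\mu/L. \tag{5.11}$$
We also have $\int_{M^{\rm out}}\rho r^{-2}\sin^2\omega\le C\mu^{3/2}+I/L$. The third field in (5.3) now gives
$$\int_{M\setminus B_{R_0}}\rho\le m\int_{R_0}^\infty\rho\,dr+C\mu/L^2. \tag{5.12}$$

*Step 3: the interior.* The metric $\rho^2|dx|^2$ is analytic, and $M$ has geodesic curvature $\varphi/\rho$ in it. Cut $M\cap\overline B_{R_0}$, at its junctions and at further points, into a bounded number of short arcs. The end tangents of each arc differ by $O(\delta)$ from those of its geodesic chord. Its length exceeds that of the chord by $O(\delta^2)$.

Let $z$ record the positions of the interior vertices and the angles $\vartheta_i$. For each arc with ends $x_-,x_+$, let $z$ also record a unit vector $v$ at $x_-$. Using the metric $\rho^2|dx|^2$, define
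$$\Phi(z)=\sum_{\rm arcs}\langle\exp_{x_-}^{-1}x_+,v\rangle+m\int_{R_0}^\infty\rho\,dr-\Theta.$$
This function is analytic even where $x_-=x_+$. There are finitely many such functions, and $z$ ranges in a compact set.

We evaluate $\Phi$ with each $v$ tangent to the chord. There each term touches the distance function from below, so it has the same first derivatives. Hence
$$\nabla\Phi=\sum\lambda_i\nabla\vartheta_i+O(\delta). \tag{5.13}$$
Since $|\Phi|$ is small, the Łojasiewicz gradient inequality gives $|\Phi|\le C\mu^{1+\gamma}$ for some $\gamma>0$. With (5.12), we obtain
$$E\le C\mu/L^2. \tag{5.14}$$

*Step 4: conclusion.* Let $C_1$ be large. If $\mu\le C_1\delta$, then (5.14) gives (5.6) with $h(E)=C/(E\log^2E)$ for small $E$.

Suppose $\mu>C_1\delta$. Some arc has $|\lambda_i|\ge\mu/2$, and by (5.2) we have $|\lambda|\ge\mu/4$ along its edge. Going outward, this edge reaches a bad point no later than the radius where $r\rho=\mu/2$. At that radius $r^2\le5L$. So (5.9) gives $I\ge c\mu/L$.

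Introduce parameters $u_i$ and the function
$$q(z,u)=-\sum u_i(\vartheta_i-\vartheta_{K(i)}).$$
We evaluate it at $u_i=\lambda_i/\mu$. By (5.11), $c/L\le q\le C/L$. So we can choose $b$ in a fixed compact subinterval of $(0,\infty)$ such that $bq^{-2}e^{-b/q}=\mu$. Consider the definable function
$$G(z,u,b)=\Phi(z)+e^{-b/q(z,u)}$$
on a bounded open set where $q>0$ and $G>0$.

At our point, $G$ is comparable to $\mu/L^2$, so $E\le CG$. By (5.7), (5.10) and (5.13),
$$|\nabla_zG|\le C\delta,\qquad|\nabla_{u,b}G|\le C\mu/L\le CG\log(1/G).$$
Now (5.4) and (5.5) give $C\delta\,\Psi'(G)\ge1$. After enlarging it, we may assume that $\Psi'$ is nonincreasing. So (5.6) holds with $h(E)=C\Psi'(E/C)$. Finally, take the sum of the finitely many functions $h$ obtained. ∎

## 6. The flow at a singular time

Let $N_t$ be a flow with flips on $[0,T)$, with $T<\infty$. Let $\Sigma$ be the limit at $(p,T)$ given by Theorem 5.4, and let $R_0>4$ be as in its proof. For large $\sigma$, the network $M_\sigma\cap B_{R_0}$ moves by an isotopy. Its junctions can accumulate only at the vertices of the finite graph $\operatorname{spt}\Sigma$. So each junction and each edge converges.

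**Lemma 6.1.** *The rays of $\Sigma$ have multiplicity at most two. If $M_\sigma\cap B_{R_0}$ has no cycle, then $\Sigma$ is empty, or is a line, a regular triod or a cross, with multiplicity one.*

*Proof.* No face of $M_\sigma$ inside $B_{R_0}$ is a hexagon or an annulus without corners. Indeed, by (2.4) its unrescaled area would be constant, but this area is $O(T-t)$. By Lemma 5.2, every strip is therefore unbounded. It converges to a line through $0$, or to a half-line in such a line.

We claim that this limit does not contain $0$. Suppose it does, and take it to be the $x_1$-axis or $\{x_1\ge a\}$ with $a\le0$. For $q=(1-\xi^2/8)_+$ and $w_0=q^3$, we have
$$w_0''+\tfrac\xi2w_0'+\tfrac9{10}w_0=q\big(3-\tfrac{27}4q+\tfrac{39}{10}q^2\big)\ge c\,(|w_0'|+|w_0''|).$$
For small $\eta>0$, the same inequality holds for the function $w$ which equals $w_0(\xi-\eta)$ for $\xi\ge\eta$ and $1$ for $\xi\le\eta$. In the case of a whole line, we use $w(|\xi|)$.

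Put $\zeta=w(x_1/\sqrt{T-t})$, and let $A(t)$ be the integral of $\zeta$ over the unrescaled strip. Where $\zeta$ is not constant, the sheets are graphs $u_1<u_2$ whose rescalings tend smoothly to zero. An end has three corners, so (2.5) gives
$$A'=\int(u_2-u_1)\big(\zeta_t+(\mathsf a\,\zeta_{x_1})_{x_1}\big)dx_1,$$
where $\arctan u_2'-\arctan u_1'=\mathsf a\,(u_2'-u_1')$. Here $\mathsf a\to1$ and $\sqrt{T-t}\,\mathsf a_{x_1}\to0$. Hence $A'\ge-\frac9{10}A/(T-t)$, and $A\ge c(T-t)^{9/10}$. This contradicts $A=O(T-t)$ and proves the claim.

Suppose a ray has three consecutive sheets. Both strips end at the end point $O$ of the middle sheet. The other two edges at $O$ lead to the middle corners of the two ends. From these corners, two almost parallel edges point towards the origin. So the third face at $O$ is thin and has three corners near $O$. As in Lemma 5.2, it either closes to a hexagon or continues as a strip through $0$. Both have been excluded.

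If there is no cycle, Lemma 5.1(c) and the claim show that $\Sigma$ is a cone of multiplicity one. Its directions are distinct vertices of a regular hexagon, with sum zero. So a nonempty $\Sigma$ is a line, a triod, a cross, or six rays. The last case is impossible, because a trivalent tree has two ends at one junction, and they bound a sector of angle $2\pi/3$. ∎

**Lemma 6.2.** *Points $(p_j,t_j)\ne(p,T)$, with $t_j\le T$, at which the blow-up limit is a cross cannot converge to $(p,T)$.*

*Proof.* Suppose they do. Those with $t_j<T$ are flips, so Lemma 5.1(a) gives $r_j=|p_j-p|\gg\sqrt{T-t_j}$. Rescaled by $r_j$ about $(p,T)$, the flows converge to $\sqrt{-t}\,\Sigma$. The points converge to some $(y,0)$ with $|y|=1$.

Let $M^j_\sigma$ be the rescaled flow centered at $(p_j,t_j)$. At a scale $\kappa_jr_j$, where $\kappa_j\to0$ slowly, it converges to a line. The multiplicity of this line is that of the ray through $y$, so it is at most two. The density at $(p_j,t_j)$ is two. By monotonicity the line is double, and $2\le F\le2+o(1)$ at all smaller scales.

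As $\sigma\to\infty$, $M^j_\sigma$ tends to a cross. Take the first time when its distance from the set of double lines equals a small fixed number. These networks form an almost shrinking sequence, and its limit contradicts Lemma 5.3. ∎

**Proof of Theorem 1.3.** For $T<\infty$, use Lemma 6.2 and the compactness of $\mathbb T$. For $T=\infty$, the integral $\iint k^2$ is bounded by the initial length. So Theorem 1.4 applies at all large times. It shows that there are no further flips and that $\sup|k|\to0$. ∎

We say that an arc ending at $p$ is *tangent* to a ray from $p$ if, for every wedge about the ray, the arc lies in this wedge near $p$.

**Proposition 6.3.** *As $t\uparrow T$, $N_t$ converges to a finite embedded graph $\Gamma$. The convergence holds as measures, and smoothly outside a finite set $P$. For each $p\in P$:*

*(a) Every arc of $\Gamma$ ending at $p$ is tangent to a ray, and each ray carries at most two arcs. Every weak limit of $r^{-1}(\Gamma-p)$, as $r\to0$, has density at most two on these rays.*

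*(b) There is a small topological disc $\Delta$ about $p$ in which $\Gamma$ is a star with center $p$, and $N_t\cap\Delta$ is connected for $t$ near $T$.*

*(c) Either a face vanishes at $p$, or $\Sigma$ is a cross and $\Gamma$ has exactly one arc tangent to each of its rays.*

*Proof.* By Theorem 1.3, the flow is smooth near $T$. Let $P$ consist of the points where $\Sigma$ is a cross or where $M_\sigma\cap B_{R_0}$ has a cycle. There are finitely many points of the first kind, by Lemma 6.2. At each point of the second kind a different face vanishes. Elsewhere, Lemma 6.1 and (R) give smooth convergence. The bound on the length ratios gives convergence as measures.

Outside $P$, the limit has finitely many junctions and finitely many closed curves. So, near $p$, it consists of smooth arcs. By the length bound, only finitely many arcs cross a given annulus, and at most $D$ of them end at $p$. Thus $\Gamma$ is a star near $p$.

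By (2.3) and Theorem 5.4, its arcs are tangent to rays of $\Sigma$. The inequality $\frac d{dt}\int\chi^2\le\int|D\chi|^2$ shows that every limit of $r^{-1}(\Gamma-p)$ is bounded by the asymptotic cone of $\Sigma$, counted with multiplicity. With Lemma 6.1, this proves (a). On a ray of multiplicity one, (R) applied to the rescaled flows gives exactly one arc. This proves (c).

Choose $\partial\Delta$ to cross each arc once, transversally. For $t$ near $T$, each component of $N_t\cap\Delta$ is a smooth flow, and its distance from $p$ tends to zero. Two such components would contradict the avoidance principle. This proves (b). ∎

## 7. Restarting the flow

The graph $\Gamma$ may have cusps, and we have no curvature bound near $P$. We first prove a compactness lemma which needs no control at such a point.

**Lemma 7.1.** *Let smooth flows, with $n$ and $D$ fixed, converge weakly on $0<t\le t_0$. Suppose that on compact subsets of $\{t>0\}$ their junctions are uniformly separated and their cycles have lengths bounded below. Let $X$ be the set where the limit has density at least two. If $X\cup\{(p,0)\}$ is a compact subset of $\mathbb R^2\times[0,t_0]$, then $X$ is empty and the convergence is smooth for $t>0$.*

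*Proof.* By a diagonal argument and Lemma 5.1(c), each nonempty blow-up of the limit is a triod or a line with multiplicity. So (R) applies outside $X$.

Suppose $X\ne\emptyset$. Let $b=|x-p|^2+t$ attain its maximum over $X$ at $(y,t_1)$. The density there is an integer $m\ge2$. For all small $r$, Lemma 5.1 shows that in
$$B_{20r}(y)\times[t_1-r^2,\ t_1-r^2/16]$$
the limit consists of $m$ ordered smooth graphs. After rescaling, they become flat as $r\to0$.

Let $v\ge0$ be a supersolution of the heat equation on one of these sheets, or the gap between two of them. Let $v_r$ be its minimum over $B_{10r}(y)$ at the time $t_1-r^2$. After rescaling, the equation for $v$ is close to the heat equation. Comparison with a small perturbation of $1-(\xi^2+2t)/100$ gives $v_{r/4}\ge v_r/2$. The change of coordinates between two consecutive scales alters a gap only by a factor $1+o(1)$.

If $v$ is not identically zero, the strong maximum principle and iteration give $v_r\ge c\sqrt r$ along a sequence $r\to0$.

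The gaps are $O(r)$, so they vanish and the sheet lies in $X$. On this sheet, $v=b(y,t_1)-b$ is therefore nonnegative. It is $O(r)$ and satisfies $v_t-v_{ss}=1$. This is a contradiction. ∎

**Theorem 7.2.** *Let $\Gamma\subset\mathbb T$ be a finite embedded graph with bounded length ratios and no vertex of valence less than two. Suppose that Proposition 6.3(a) holds at the points of a finite set $P$. Suppose that near every other point, $\Gamma$ is the last slice of a smooth flow of regular networks.*

*Then there is a smooth flow of regular networks $N_t$, $0<t\le t_0$, which tends to $\Gamma$ as a measure and smoothly continues the given flows outside $P$. It is obtained from $\Gamma$ by replacing the points of $P$ with trees. If $p\in P$ has at least two rays, then $t^{-1/2}(N_t-p)$ converges locally smoothly to a tree expander asymptotic to them.*

*Proof.* We describe the construction at one point $p=0$, and perform it at all points of $P$ together.

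*Step 1: approximation.* Let $r_j\to0$. Going outward along each arc from $0$, delete the part before its last point on the circle of radius $\sqrt{r_j}$.

If there is only one ray, it carries two arcs. We join them by a short cap inside the circle.

Otherwise fix a tree expander $\mathcal E$ by (X), and insert $r_j\mathcal E$ in the ball of radius $\sqrt{r_j}/2$. Continue each end almost radially to its arc. If a ray carries two arcs, split the end just inside the circle by a junction with straight edges. We call this junction a *fork*.

After rounding corners, we obtain regular networks $N^j_0$. Their length ratios are bounded, and the areas of their faces are bounded below. Let $N^j_t$ be their maximal flows, which by (E) are smooth up to $t=0$. Outside $P$ they continue the given flows. By (R), they converge smoothly outside any neighborhood of $P$, for a time depending on that neighborhood.

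Put $\hat t=t+r_j^2$. Choose $R$ so large that the junctions of $\mathcal E$ lie in $B_{R/2}$. By (2.3), we may also assume that near $0$, and outside $B_{R\sqrt{\hat t}}$, the flows lie in disjoint wedges about the rays. Let $2\kappa>0$ be smaller than the distances between the junctions of $\mathcal E$. Consider the condition:

**(H)** The junctions coming from $\mathcal E$ lie in $\{|x|\le R\sqrt{\hat t}\}$, the forks lie in $\{|x|\ge R\sqrt{\hat t}\}$, and any two junctions have distance at least $\kappa\sqrt{\hat t}$.

It holds strictly at $t=0$.

**Claim.** *Suppose $t_j\to0$ and (H) holds on $[0,t_j]$. Then $\hat t_j^{-1/2}N^j_{t_j}$ converges locally smoothly to $\mathcal E$, or to the empty set if there is only one ray.*

Rescale parabolically, using the time $\hat t/\hat t_j$, which we again call $t$. The rescaled flows start at the times $r_j^2/\hat t_j$. If these times have a positive limit, extend the flows backward by $\sqrt t\,\mathcal E$ on balls which exhaust the plane. In either case a subsequence converges weakly on $(0,1]$. The initial measure of the limit is supported on the rays. It has density at most two, and at most one if we have extended the flows.

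*Step 2: the ends of the limit.* Let $(y_i,t_i)$ be points of the limit flow with $|y_i|/\sqrt{t_i}\to\infty$. Rescale about $y_i$ by $\sqrt{t_i}$. By avoidance, a second limit is supported on a line. By the constancy theorem, its multiplicity is an integer, constant along the line, at almost every time. This multiplicity is nonincreasing and at most two.

Suppose it equals two on an interval $(0,t')$. The second limit is also a limit of rescalings of $N^j$, with $j$ large compared with $i$. By Lemma 5.1, these consist near $y_i$ of two almost parallel graphs, on every compact subinterval of $(0,t')$.

By (H), each fork stays in its own wedge. Comparing single edges with circles, we see that only the edges which began in this wedge can reach $y_i$. Suppose there are at least two rays. If the wedge has no fork, or its fork lies beyond $y_i$, these edges cross the section of the wedge at $y_i$ an odd number of times. So there is a fork on the inner side, and the two graphs cut off a disc with one corner. If there is only one ray, they cut off a disc with no corner.

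Consider the part of the face between the two arcs which lies on the inner side of a section. Let $A(t)$ be its area, averaged over the sections in a unit interval at $y_i$. Initially $A=o(1)$, since the arcs are tangent to the same ray and $j$ is large compared with $i$.

By Gauss–Bonnet, the derivative of the area for one section is bounded by a constant times one plus the number of crossings. Averaging and using the length bound, we get $|A'|\le C$. On compact subintervals of $(0,t')$, (2.5) gives $A'\le-2\pi/3+o(1)$. So $A$ becomes negative, which is impossible.

Thus the multiplicity is at most one. By (R), there is $K$ such that in $\{|y|\ge K\sqrt t\}$ the first limit has at most one smooth graphical sheet over each ray. Its slope tends to zero as $|y|/\sqrt t\to\infty$. Consequently the forks leave every compact set. If there is only one ray, so does the whole edge with the cap, and the claim follows in that case. Otherwise there is exactly one sheet over each ray.

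*Step 3: identification of the limit.* By (H) and Lemma 7.1, the convergence is smooth everywhere for $t>0$. The limit is a tree in the topological class of $\mathcal E$. Rescalings of this limit are limits of the same kind, so compactness gives $|k|\le C/\sqrt t$ in $\{|y|\le K\sqrt t\}$.

We now use the argument of [INS]. On a tree, $\theta$ lifts to a real function, and it has bounded oscillation. Let $\beta$ be continuous with $\beta_s=-\langle x,\nu\rangle$. After adding a function of time, we have $\beta_t=\beta_{ss}-2\theta$. So $w=\beta+2t\theta$ solves the heat equation, and its outward derivatives sum to zero at each junction.

For suitable constants $c(t)$, the function $w-c(t)$ has quadratic growth and tends to zero locally uniformly as $t\to0$. By the computation (2.2), $\int(w-c(t_1))^2\rho_{y,t_2}$ is nonincreasing on $[t_1,t_2)$. Letting $t_1\to0$ shows that $w$ is constant at each time. Hence $2tk=\langle x,\nu\rangle$. By (X), the limit is $\sqrt t\,\mathcal E$. The claim is proved.

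*Step 4: passage to the limit.* By (2.4), no face of $N^j_t$ vanishes before a uniform time. By Proposition 6.3, a singularity before that time is a cross, where two junctions collide. So during that time the flow stays smooth as long as (H) holds.

Suppose equality first occurs in (H) at times $t_j\to0$. By the claim, the junctions of $\mathcal E$ satisfy (H) strictly at $t_j$. The forks lie in different wedges, at distances much larger than $\sqrt{\hat t_j}$ from $0$. This is a contradiction. Hence the flows are smooth and satisfy (H) on a uniform interval $[0,t_0]$.

Let $j\to\infty$. After decreasing $t_0$, the points of density at least two lie in small discs about $P$, and as $t\to0$ they can accumulate only at $P$. Lemma 7.1 gives smooth convergence for $t>0$ to a flow of regular networks of the same topological type.

The initial graph is attained smoothly outside $P$, and hence as a measure, by the length bound. The last assertion of the theorem follows from the claim by a diagonal argument. ∎

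## 8. Proof of the global existence theorem 1.1

Let $N_t$ be the maximal smooth flow from $N_0$. If it stops at a finite time $T_1$, Proposition 6.3 gives the graph $\Gamma_1$. Delete isolated points and edges with a free end to obtain $\Gamma_1'$. This does not change the number of faces. It may leave vertices of valence two, which we add to $P$. Theorem 7.2 restarts the flow from $\Gamma_1'$, and we repeat the procedure.

At each singular point, a connected network in a disc is replaced by a tree, by Proposition 6.3(b). So the number of faces never increases, and it decreases whenever a face vanishes. It is therefore constant from some time on.

At a singular time when no face vanishes, every point of $P$ is a cross with four arcs, by Proposition 6.3(c). Nothing is deleted, and Theorem 7.2 shows that each of these points is a flip. So from some time on we have a flow with flips, defined up to the supremum $T\le\infty$ of the times reached by the construction.

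By Theorem 1.3 there are only finitely many flips. So the construction stops after finitely many steps, with a smooth flow on $(T_l,\infty)$. The decay of the curvature was shown in the proof of Theorem 1.3. ∎

For Corollary 1.2, place the network inside a circle in a large flat torus. By the avoidance principle, the flow is empty by the time this circle has shrunk to a point. ∎
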